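\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ol}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ins}{in}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Submodular Matroid Parity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximization of a monotone submodular function under a \emph{matroid parity} constraint: the ground set of a matroid is partitioned into pairs, and a set of pairs is feasible if its union is independent. For general matroids, the best approximation ratio we know of in the literature is the $1/3$ of the greedy algorithm.

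In the first part, we prove that the difference between two feasible sets is a fractional combination of exchanges of constant size, in which all elements are used almost equally. This gives a $1/2-\eps$ approximation, even in the presence of a constant number of knapsack constraints.

In the second part, we show that $1/2$ is not the limit. A non-oblivious local search achieves $1/2+\delta_0$ in polynomial time, for a very small absolute constant $\delta_0>0$. The proof shows that a search stalled at $1/2$ must hold a solution on which the objective resembles a vertex cover function, and that this structure cannot survive the insertion of new elements.
\end{abstract}

\paragraph*{Keywords} Matroid parity, submodular function, local search, jump system

\section{Introduction}

\paragraph{The Submodular Matroid Parity Problem}
Let $\M$ be a matroid whose elements, called \emph{points}, are partitioned into a set $V$ of $n$ \emph{pairs}. For $S\subseteq V$, we denote by $\ol S$ the set of points in the pairs of $S$. We call $S$ \emph{feasible} if $\ol S$ is independent. We are also given a monotone submodular function $f:2^V\to\mathbb{R}^+$, and we write $f(A\mid S)=f(A\cup S)-f(S)$. The goal is to find a feasible set maximizing $f$, and the maximum is denoted $\OPT$. Both $\M$ and $f$ are accessed through oracles.

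This constraint contains matchings in general graphs, the intersection of two matroids, and $2$-matchoids. Unlike the first two, it is hard already for the cardinality objective, where an exact solution needs exponentially many oracle calls~\cite{JK,Lov}. For that objective, Lee, Sviridenko and Vondr\'ak~\cite{LSV13} give an approximation scheme. For linearly represented matroids, Iwata and Kobayashi~\cite{IK} solve the weighted problem exactly.

For submodular objectives, the greedy algorithm gives $1/3$~\cite{FNW,CCPV}, and no ratio above $1-1/e$ is possible with polynomially many queries~\cite{NW}. Local search reaches $1/2-\eps$ in two special cases: the intersection of two matroids~\cite{LSV10} (see~\cite{CRSVZ} for a recent version with a cardinality requirement), and $2$-exchange systems, which include matchings~\cite{FNSW}. When the pairs are replaced by groups of $k$ points, the ratio $1/(k+1)$ of greedy was recently improved to $1/(0.819k+O(\sqrt k))$ by Feldman and Ward~\cite{FW26}, and to $1/(k/2+o(k))$ by Singer and Thiery~\cite{ST}. These bounds are asymptotic in $k$. For $k=2$, it was to our knowledge open whether $1/2$ can be approached, let alone exceeded. We answer both questions.

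\begin{theorem}\label{thm:main}
There is an absolute constant $\delta_0>0$ and a randomized polynomial-time algorithm that, for every matroid parity constraint and every monotone submodular function, returns a feasible set of expected value at least $(1/2+\delta_0)\cdot\OPT$.
\end{theorem}

This ratio is also above those known for the two special cases just mentioned. The constant $\delta_0$ is tiny and the degree of the polynomial is huge, and we have not tried to optimize either. If one settles for $1/2-\eps$, much simpler algorithms suffice, and they tolerate additional constraints.

\begin{theorem}\label{thm:half}
Fix $\eps>0$ and an integer $d$. For monotone submodular matroid parity, there is:
\begin{enumerate}[(i)]
\item a deterministic $1/2-\eps$ approximation using $n^{O(1/\eps^2)}$ arithmetic operations and oracle calls;
\item a randomized polynomial-time $1/2-\eps$ approximation (in expectation) when $d$ knapsack constraints are imposed as well.
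\end{enumerate}
\end{theorem}

For comparison with (ii), the ratio $(1-e^{-3})/3\approx 0.317$ is obtained in~\cite{SSS} for two matroids and one knapsack, and $1/(2d+3)-\eps$ is obtained in~\cite{BV} for any $2$-system and $d$ knapsacks.

\paragraph*{Non-Oblivious Search with Long Exchanges}
Our starting point is an idea of Huang and Sellier~\cite{HS}. To maximize a vertex cover function under two matroids, they combine the long exchanges of Lee et al.~\cite{LSV10} with a potential in the style of Filmus and Ward~\cite{FW12,FW14}, and obtain $2/3-\eps$. Their potential counts an edge covered once with coefficient $1$, and an edge covered twice with coefficient $3/2$. Equivalently, it is twice the expected value of a random half of the solution. Two obstacles stand between this idea and Theorem~\ref{thm:main}.

The first is that the exchanges of~\cite{LSV10} come from the directed exchange graph of matroid intersection, which has no counterpart for matroid parity. Section~\ref{sec:framework} states a replacement (Theorem~\ref{thm:decomp}), and Section~\ref{sec:decomp} proves it. We deduce from a result of Kobayashi, Murota and Tanaka~\cite{KMT} that the edges of a certain polytope change few unpaired points. We then follow a parametric simplex path in that polytope.

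The second is that a long exchange may remove at once all the elements that cover the same item. For vertex cover there are at most two such elements, but in general the reward for multiple coverage can be lost entirely. We therefore use the potential for another purpose. With a small sampling rate, it keeps the sum of the individual values of the chosen elements close to $\OPT$. If the search is nevertheless stuck at $\OPT/2$, we show that essentially every element shares all its value with two \emph{partners}, like a vertex of degree two in a vertex cover instance (Lemma~\ref{lem:partners}). The algorithm ends with two short phases, whose new elements cannot all have such partners. As in the Poisson process of Ganz Rozenman et al.~\cite{GKSS} for one matroid, each step is a random exchange that does as well in expectation as a random exchange with an optimal solution.

\section{Exchange Framework}\label{sec:framework}

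We discard the pairs that are infeasible on their own. We also subtract $f(\emptyset)$ from $f$, which only makes approximation harder. Throughout, $O$ is an optimal solution. We replace each pair by two parallel copies, and evaluate $f$ on a set of copies through the original pairs. A feasible set $S$ contains at most one copy of each pair, so whenever we compare $S$ with $O$ we may assume that they are disjoint.

We use the following standard inequality. Let $\psi$ be monotone submodular with $\psi(\emptyset)=0$, and let $W$ and $O$ be disjoint ordered sets. Set $w(a)=\psi(a\mid W_{<a})$ for $a\in W$, and $v(b)=\psi(b\mid W\cup O_{<b})$ for $b\in O$. Then $w(W)=\psi(W)$ and $v(O)=\psi(O\mid W)$, and by submodularity
\begin{equation}\label{eq:chain}
\psi((W\setminus A)\cup B)\ \ge\ \psi(W)-w(A\cap W)+v(B)\qquad\text{for all $A$ and all }B\subseteq O .
\end{equation}

Any two disjoint feasible sets $S$ and $O$ can be \emph{padded} as follows. Restrict the matroid to $\ol S\cup\ol O$. Add to the smaller set dummy pairs, made of coloops and of no value, until $|S|=|O|$. Finally, truncate the matroid to rank $2|S|$. Now $\ol S$ and $\ol O$ are bases, and an independent set of the new matroid is independent in $\M$ once its dummy points are deleted.

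\begin{definition}
Let $S,O$ be disjoint sets of pairs such that $\ol S$ and $\ol O$ are bases. A \emph{piece} from $S$ to $O$ is a set $P\subseteq\ol S\cup\ol O$ such that $\ol S\,\triangle\,P$ is a base and $P\cap\ol O$ is a union of pairs. Its \emph{size} is $\|P\|=|P\cap\ol S|=|P\cap\ol O|$. The piece \emph{splits} a pair of $S$ if it contains exactly one of its points.
\end{definition}

For $0<\xi\le1$, set $s(\xi)=\lceil 2^{20}/\xi^2\rceil$.

\begin{theorem}\label{thm:decomp}
One can give weights $\lambda_P\ge0$ to the nonempty pieces of size at most $s(\xi)$ so that
\begin{enumerate}[(i)]
\item for each point of $\ol S\cup\ol O$, the pieces containing it have total weight exactly $1$;
\item for each pair of $S$, the pieces splitting it have total weight at most $\xi$.
\end{enumerate}
\end{theorem}

The proof is in the next section. An \emph{exchange} for $S$ is a couple $(A,B)$ with $A\subseteq S$ and $B\subseteq V\setminus S$ such that $(S\setminus A)\cup B$ is feasible. Its size is $\max\{|A|,|B|\}$.

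\begin{corollary}\label{cor:exch}
Let $S,O$ be any disjoint feasible sets. There is a family of exchanges $(A,B)$ for $S$, with $B\subseteq O$, of size at most $s(\xi)$, and with nonnegative weights of sum at most $n$, such that each $b\in O$ is added with total weight $1$ and each $a\in S$ is removed with total weight between $1$ and $1+\xi$.
\end{corollary}

\begin{proof}
Pad $S$ and $O$ and apply Theorem~\ref{thm:decomp}. For a piece $P$, let $A$ consist of the non-dummy pairs of $S$ meeting $P$, and $B$ of the non-dummy pairs of $O$ inside $P$. The weight of the pieces meeting $a\in S$ is $1$ plus half the weight of those splitting it. Finally, $\sum_P\lambda_P\|P\|\le 2n$, and $\|P\|\ge2$ for each $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}(i)]
Start from the best single pair. As long as some exchange of size at most $s(\xi)$ multiplies $f(S)$ by more than $1+\xi/n$, apply it. There are $O(n\log n/\xi)$ such steps. At the end, summing~\eqref{eq:chain} over the family of Corollary~\ref{cor:exch} gives $f(O\mid S)-(1+\xi)f(S)\le\xi f(S)$. Hence $\OPT\le(2+2\xi)f(S)$, and we take $\xi=\eps$.
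\end{proof}

For our randomized algorithms we need one more normalization. The value $\OPT$ lies between the best singleton value and $n$ times this value. So, for any constant $\zeta>0$, we can try $O(\log n)$ numbers $\tau$, one of which satisfies $\tau\le\OPT\le(1+\zeta)\tau$. We replace $f$ by $\min\{f,\tau\}/\tau$, which is still monotone submodular. For the right guess,
\begin{equation}\label{eq:norm}
0\le f\le1\qquad\text{and}\qquad f(O\mid R)=1-f(R)\quad\text{for every }R\subseteq V.
\end{equation}

\section{Proof of Theorem~\ref{thm:decomp}}\label{sec:decomp}

\subsection{Adjacent Bases}

For $x,y\in\mathbb{Z}^E$, a \emph{step from $x$ toward $y$} is a positive or negative unit vector $p$ with $\|x+p-y\|_1=\|x-y\|_1-1$. Consider a function $g:\mathbb{Z}^E\to\mathbb{R}\cup\{-\infty\}$ that is finite on a finite nonempty set, its domain. It is \emph{M-concave} (on a constant-parity jump system) if, for all $x,y$ in the domain and every step $p$ from $x$ toward $y$, there is a step $q$ from $x+p$ toward $y$ with
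\[g(x)+g(y)\le g(x+p+q)+g(y-p-q).\]

\begin{theorem}[Closure under aggregation~\cite{KMT}]\label{thm:kmt}
Let $g$ be M-concave and let $E_1,\dots,E_m$ be a partition of $E$. Then the function $z\mapsto\max\{g(x): x(E_j)=z_j\text{ for all }j\}$ on $\mathbb{Z}^m$ is M-concave.
\end{theorem}

\begin{lemma}\label{lem:edge}
In a matroid, fix some disjoint pairs of points, called \emph{glued}, and call the other points \emph{free}. Let $\mathcal B$ be the family of bases that contain both points or neither point of each glued pair. Two members of $\mathcal B$ that are adjacent in the convex hull of $\mathcal B$ differ in at most two free points.
\end{lemma}

\begin{proof}
Choose a linear objective whose only maximizers in $\mathcal B$ are the two given bases. Let $g$ equal this objective on the incidence vectors of all the bases of the matroid, and $-\infty$ elsewhere. By symmetric basis exchange~\cite{Bru}, $g$ is M-concave. Negate one coordinate in each glued pair, which preserves the definition. Then aggregate the two coordinates of each glued pair. The resulting function $\hat g$ is M-concave by Theorem~\ref{thm:kmt}.

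A base belongs to $\mathcal B$ exactly when all its aggregated coordinates are zero. Let $x,y$ be the images of the two given bases. They are the only maximizers of $\hat g$ among the vectors whose aggregated coordinates are zero. Suppose that $\|x-y\|_1>2$, and take steps $p,q$ as in the definition. Both are in free coordinates, so $x+p+q$ and $y-p-q$ are maximizers too. But $x+p+q$ is neither $x$ nor $y$, a contradiction.
\end{proof}

\subsection{Halving the Size of a Piece}

We prove the dual form of Theorem~\ref{thm:decomp}. Let $u$ be an arbitrary real weight function on the points, and let $\rho:S\to\mathbb{R}^+$ be a penalty. For a piece $P$, define
\[\val(P)=u(P)-\sum_{a\text{ split by }P}\rho(a).\]
We give each point of $\ol S$ the penalty of its pair, and denote by $\rho(P)$ the total penalty of the points of $P\cap\ol S$.

\begin{lemma}\label{lem:halving}
Let $M\ge256$. If $\val(P)\le0$ for all pieces of size at most $M/2$, then $\val(P)\le\frac{128}{\sqrt M}\,\rho(P)$ for all pieces of size at most $M$.
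\end{lemma}

The idea is to unglue about $\sqrt M$ cheap pairs of a counterexample, and to raise gradually the reward for using their points. By Lemma~\ref{lem:edge}, the best piece can only grow by small jumps. So it must at some time have an intermediate size, which the hypothesis forbids.

\begin{proof}
Suppose that a piece $W_0$ of size at most $M$ violates the conclusion. Among the nonempty pieces contained in $W_0$, let $W$ maximize the ratio $\mu=\val(W)/\|W\|$. Then $\mu>128\rho(W_0)/M^{3/2}\ge0$, and so $\|W\|>M/2$.

Set $r=\mu\sqrt M/32$. As $\rho(W_0)<rM/4$, more than $M/4\ge4\sqrt M$ points of $W\cap\ol S$ have penalty at most $r$. Choose a set $C$ of $k$ such points, with $3\sqrt M\le k\le4\sqrt M$, so that each pair contained in $W$ is either inside $C$ or disjoint from $C$.

Glue all the pairs that are contained in $W$ and disjoint from $C$. Let $\mathcal P$ be the family of pieces $P\subseteq W$ that contain both points or neither point of each glued pair. It includes $\emptyset$ and $W$. Consider the minor obtained by contracting $\ol S\setminus W$ and restricting to $W$. The map $P\mapsto(W\cap\ol S)\,\triangle\,P$ is affine, and identifies $\mathcal P$ with the family $\mathcal B$ of Lemma~\ref{lem:edge} for this minor. Writing $c(P)=|P\cap C|$, we conclude that $c$ changes by at most $2$ along each edge of the convex hull of $\mathcal P$.

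A pair with exactly one point in $W$ is split by $P\subseteq W$ if and only if $P$ contains that point. Subtracting these penalties from $u$ gives a linear function $\tilde u$. The only other pairs that $P\in\mathcal P$ can split are inside $C$, so
\begin{equation}\label{eq:utilde}
\tilde u(W)=\val(W)\qquad\text{and}\qquad\tilde u(P)\le\val(P)+r\cdot\min\{c(P),\,k-c(P)\}.
\end{equation}
For $t\in[-r,r]$, consider the linear objective
\[\Phi_t(P)=\tilde u(P)-\mu\|P\|+t\cdot c(P)-\frac{8(t+r)}{M}\|P\|\]
on $\mathcal P$. Note that $\Phi_t(\emptyset)=0$. We make three observations.

\begin{enumerate}[(a)]
\item \emph{The empty piece is optimal for $t=-r$.} Indeed, by~\eqref{eq:utilde} and the choice of $W$, we have $\Phi_{-r}(P)\le\val(P)-\mu\|P\|\le0$.
\item \emph{No piece with $M/4<\|P\|\le M/2$ is optimal for any $t$.} Such a piece has $\val(P)\le0$, so $\Phi_t(P)<2rk-\mu M/4\le0$.
\item \emph{No piece with $\|P\|\le M/2$ is optimal for $t=r$.} Write $c=c(P)\le\|P\|$, so that $\Phi_r(P)\le r\min\{c,k-c\}+rc-\mu c$. If $c\ge k/4$, this is at most $rk-\mu k/4\le rk-24r$. Otherwise it is at most $rk/2\le rk-24r$, because $k\ge48$. On the other hand, $\Phi_r(W)\ge rk-16r$.
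\end{enumerate}

Now start from $\emptyset$ and increase $t$ from $-r$ to $r$, maintaining an optimal piece. The derivative of $\Phi_t(P)$ in $t$ is $\chi(P)=c(P)-8\|P\|/M$. If the current piece is about to lose its optimality, then it does not maximize $\chi$ on the optimal face. In that case we move to an adjacent vertex of this face with larger $\chi$. This happens finitely many times. In each move $c$ grows by at most $2$ and $\chi$ increases, so the size grows by less than $M/4$. By (b), the size therefore never exceeds $M/4$. This contradicts (c).
\end{proof}

We can now prove Theorem~\ref{thm:decomp}. Let $s=s(\xi)$. If the weights do not exist, Farkas' lemma gives $u$ and $\rho\ge0$ such that $\val(P)\le0$ for all pieces of size at most $s$, while $u(\ol S\cup\ol O)>\xi\sum_{a\in S}\rho(a)$. Apply Lemma~\ref{lem:halving} with $M=2s,4s,8s,\dots$. After each application, subtract $128\rho/\sqrt M$ from $u$ on the points of $\ol S$, so that the hypothesis of the next application holds. For the original $u$, every piece then satisfies
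\[\val(P)\le\sum_{j\ge1}\frac{128}{\sqrt{2^js}}\,\rho(P)\le\frac{310}{\sqrt s}\,\rho(P)\le\frac\xi2\,\rho(P).\]
For the piece $P=\ol S\cup\ol O$, which splits nothing, this reads $u(\ol S\cup\ol O)\le\xi\sum_{a\in S}\rho(a)$. This is a contradiction. \qed

\section{A Local Search Algorithm Beyond $1/2$}\label{sec:beyond}

In this section we prove Theorem~\ref{thm:main}. We assume~\eqref{eq:norm}, with $\zeta=\delta/4$. Let $\xi>0$ be a small absolute constant, to be chosen at the very end, and set
\[\alpha=2^{-7},\quad\beta=2^{-17},\quad s=s(\xi),\quad\eps=\frac{\xi}{s^2},\quad\delta=\frac{\beta\eps^4}{4},\quad T=\left\lceil\ln\frac1\delta\right\rceil,\quad h=\frac1{2^{18}n}.\]
The constants hidden in $O(\cdot)$ below are absolute; in particular, they do not depend on $\xi$. We denote by $W[x]$ a random subset of $W$ containing each element independently with probability $x$.

\subsection{The Algorithm}

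Each step of the algorithm lasts $h$ units of time. There are three phases, named $X$, $Y$ and $Z$, of durations $T$, $\alpha$ and $\beta$. The current solution is partitioned as $S=X\cup Y\cup Z$, according to the phase in which each element was last inserted. Define
\[L(W)=\frac1\eps\,\E f(W[\eps]),\qquad G=\E f\big(Z\mid X\cup Y[\tfrac34]\big)+\frac1{16}f(Z\mid Y).\]
The function $L$ is the potential of~\cite{HS}, with sampling rate $\eps$ in place of $1/2$. We track the seven potentials below. Each potential $\varphi$ has a \emph{rate} $r_\varphi\in[0,2]$, which is given by the table in its active phases and is $0$ in the other phases.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
potential & active phases & rate\\\hline
$L(X)$ & $X$ & $1-\eps L(X)$\\
$L(X\cup Y)$ & $X,Y$ & $1-\eps L(X\cup Y)$\\
$L(S)$ & $X,Y,Z$ & $1-\eps L(S)$\\
$f(Y)$ & $Y$ & $1-f(Y)$\\
$f(Y\mid X)$ & $Y$ & $1-f(S)$\\
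$f(Z)$ & $Z$ & $1-f(Z)$\\
$G$ & $Z$ & $1-\E f(X\cup Z\cup Y[\frac34])+\frac1{16}(1-f(Y\cup Z))$
\end{tabular}
\end{center}

\begin{algorithm}[ht]
\caption{Non-oblivious local search for submodular matroid parity}\label{alg:main}
\begin{algorithmic}[1]
\State $S\gets\emptyset$
\For{each of the $(T+\alpha+\beta)/h$ steps}
\State list the sets $S'$ obtained from $S$ by an exchange of size at most $s(\delta)$, including $S$
\State estimate all rates at $S$, and all potentials at each $S'$, within $\eps h/3$
\State find a distribution of $S'$ maximizing $\E f(S')$ subject to the estimated constraints
\Statex \hfill $\E\varphi(S')\ge(1-h)\varphi(S)+h\,(r_\varphi(S)-4\eps)$ for all seven $\varphi$ \hfill\mbox{}
\State draw $S'$ from this distribution (take $S'=S$ if there is none) and set $S\gets S'$
\EndFor
\State \Return the best solution visited
\end{algorithmic}
\end{algorithm}

Line~5 is a linear program of polynomial size. By Hoeffding's inequality, polynomially many samples make all the estimates of Line~4 accurate with probability at least $1-\delta/4$. We analyze the process in which any inaccurate estimate is replaced by the exact value. Since $f\le1$, this changes the expected value of the output by at most $\delta/4$.

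A step can move toward any feasible subset of $S\cup O$, and not only toward $O$. To measure the benefit of this freedom, order $O$ and let $v(b)=f(b\mid S\cup O_{<b})$, so that $v(O)=1-f(S)$. Define
\[\Gamma(S)=\max\{f(K)+v(O'):K\subseteq S,\ O'\subseteq O,\ K\cup O'\text{ feasible}\}-v(O)\ \ge0 .\]

\begin{lemma}\label{lem:step}
At each step, conditionally on the current state, we have for all seven $\varphi$:
\begin{align}
\E f(S')&\ge f(S)+h\big(1-2f(S)+\eps\Gamma(S)-\delta\big),\label{eq:driftf}\\
\E\varphi(S')&\ge(1-h)\varphi(S)+h\big(r_\varphi(S)-5\eps\big).\label{eq:driftphi}
\end{align}
\end{lemma}

\begin{proof}
It suffices to find a distribution satisfying~\eqref{eq:driftf}, and satisfying~\eqref{eq:driftphi} with $3\eps$ in place of $5\eps$. Indeed, the estimates change each constraint by at most $\eps h$. Such a distribution is thus feasible in Line~5, and every feasible distribution satisfies~\eqref{eq:driftphi}.

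Let $(K,O')$ attain $\Gamma(S)$. With probability $1-\eps$, take the family of Corollary~\ref{cor:exch} for $S$ and $O$, with precision $\delta$. Otherwise, take the family for $S\setminus K$ and $O'$ in the matroid where $\ol K$ is contracted. Apply each exchange of the chosen family with probability $h$ times its weight, and do nothing with the remaining probability.

Use~\eqref{eq:chain} for $f$, ordering $S$ so that $K$ comes first. The first family has expected gain at least $h\,(v(O)-(1+\delta)f(S))$. The second has expected gain at least
\[h\,\big(v(O')-(1+\delta)(f(S)-f(K))\big)\ge h\,\big(v(O)+\Gamma(S)-(1+\delta)f(S)\big).\]
This gives~\eqref{eq:driftf}.

Each potential has the form $\psi(W)$, where $W$ is the union of the classes of its active phases and $\psi$ is monotone submodular. Before its first active phase the potential is zero. From then on, $\psi$ depends only on older classes. These can only shrink, which can only increase $\psi(W)$.

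In an active phase we have $\psi(O\mid W)\ge r_\varphi$ by~\eqref{eq:norm}. For $L$ we also use the sampling inequality $\E f(O[\eps]\mid R)\ge\eps f(O\mid R)$, which follows from submodularity. Each $a\in S$ is removed with probability at most $(1+\delta)h$, and each $b\in O$ is added with probability at least $(1-\eps)h$. So in every phase,~\eqref{eq:chain} yields $\E\varphi(S')\ge(1-h-\delta h)\varphi(S)+(1-\eps)h\,r_\varphi$. We conclude using $\varphi\le1/\eps$, $\delta\le\eps^2$ and $r_\varphi\le2$.
\end{proof}

\subsection{Every Element Has Two Partners}

By~\eqref{eq:driftf}, the value of $S$ rises above $1/2$ unless $\Gamma(S)$ is small. We now describe the solutions with small $\Gamma(S)$. We need the following theorem of Greene and Magnanti~\cite{GM}.

\begin{quote}
If $B_1,B_2$ are bases and $B_2\setminus B_1$ is partitioned into sets $D_i$, then $B_1\setminus B_2$ can be partitioned into sets $C_i$ such that each $(B_1\setminus C_i)\cup D_i$ is a base.
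\end{quote}
This is the usual statement, applied to the dual of the minor on $B_1\triangle B_2$.

\begin{lemma}\label{lem:partners}
For every feasible $S$ there is a set $K\subseteq S$ with $f(K)\le2\Gamma(S)/\eps$ and the following properties. Write $g=f(\cdot\mid K)$, $\ell(a)=g(\{a\})$, and $\ell(W)=\sum_{a\in W}\ell(a)$.
\begin{enumerate}[(i)]
\item The number $\sigma=2(1+\eps)(1-f(S))-\ell(S)$ is nonnegative.
\item For each $a\in S$, we can write $\ell(a)=p_1(a)+p_2(a)+e(a)$ with nonnegative terms, and choose distinct \emph{partners} $a_1,a_2\in S\setminus\{a\}$, so that
\[g(a\mid a_j)\le\ell(a)-p_j(a)\quad\text{for }j=1,2,\qquad\text{and}\qquad e(S)=\sum_{a\in S}e(a)\le2\xi+s^2\sigma .\]
A partner may be absent if its share $p_j(a)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v'=(1+\eps)v$. Choose $K\subseteq S$ and $O'\subseteq O$ maximizing $f(K)+v'(O')$ subject to $K\cup O'$ being feasible. Comparison with $(\emptyset,O)$ gives $v(O')\ge v(O)-f(K)/(1+\eps)$. Hence $\Gamma(S)\ge\eps f(K)/(1+\eps)$, which is the bound on $f(K)$. The elements of $K$ have $\ell(a)=0$ and need no further attention.

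Contract $\ol K$, and pad $O'$ and $S\setminus K$. Give each point $z\in\ol{O'}$ the price $y(z)=v'(b)$, where $b$ is its pair. We call the other point of $b$ the \emph{mate} of $z$. Say that a set $A\subseteq S\setminus K$ \emph{can replace} $Q\subseteq\ol{O'}$ if $(\ol{O'}\setminus Q)\cup\ol A$ is a base. In that case we may add $A$ to $K$ and delete from $O'$ the pairs meeting $Q$. By the choice of $(K,O')$,
\begin{equation}\label{eq:replace}
g(A)\le y(Q)-v'(\{b\in O':\ol b\subseteq Q\}).
\end{equation}
Moreover, the Greene--Magnanti theorem partitions $Q$ into two-point sets $Q_a$, for $a\in A$, such that $a$ can replace $Q_a$. Applying~\eqref{eq:replace} to each of them gives
\begin{equation}\label{eq:replace2}
\ell(A)\le y(Q).
\end{equation}

Now apply Theorem~\ref{thm:decomp} in the reverse direction, from $O'$ to $S\setminus K$, with precision $\xi$. Each piece is $P=Q\cup\ol A$, where $A$ can replace $Q$ and $|A|\le s/2$. Its \emph{slack} $\sigma_P=y(Q)-\ell(A)$ is nonnegative by~\eqref{eq:replace2}. Since every point is covered with weight exactly $1$, we have $\sum_P\lambda_P\sigma_P=2v'(O')-\ell(S)\le\sigma$. This proves (i).

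For (ii), let $I(a,a')=\ell(a)+\ell(a')-g(\{a,a'\})\ge0$. Let $J(a)$ be the largest sum of $I(a,a')$ over at most two distinct elements $a'\in S\setminus\{a\}$, and set $e(a)=\max\{0,\ell(a)-J(a)\}$. Take as partners of $a$ the elements attaining $J(a)$, and choose shares $p_j(a)\le I(a,a_j)$ summing to $\ell(a)-e(a)$. It remains to bound $e(S)$.

Fix a piece $P=Q\cup\ol A$ and a partition $(Q_a)_{a\in A}$ as above. Call a point of $Q$ \emph{loose} if its mate is not in $Q$. We claim that for each $a\in A$,
\begin{equation}\label{eq:local}
e(a)\le y(\text{loose points of }Q_a)+2|A|\,\sigma_P .
\end{equation}
Let $\sigma_a=y(Q_a)-\ell(a)$, which lies in $[0,\sigma_P]$. If the two points of $Q_a$ are mates, then~\eqref{eq:replace} gives $\ell(a)\le y(Q_a)/2$. So $\ell(a)\le\sigma_a$, and~\eqref{eq:local} holds.

Otherwise, apply the Greene--Magnanti theorem to the bases $(\ol{O'}\setminus Q_a)\cup\ol a$ and $(\ol{O'}\setminus Q)\cup\ol A$. It partitions $Q\setminus Q_a$ into sets $Q'_{a'}$, for $a'\in A\setminus\{a\}$, such that $\{a,a'\}$ can replace $Q_a\cup Q'_{a'}$. Let $d_{a'}=y(Q'_{a'})-\ell(a')$. By~\eqref{eq:replace2}, each $d_{a'}$ is at least $-\sigma_a$. These numbers sum to $\sigma_P-\sigma_a$, so $\sigma_a+d_{a'}\le|A|\sigma_P$ for each $a'$. Inequality~\eqref{eq:replace} for $\{a,a'\}$ now gives
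\[I(a,a')\ \ge\ y(\{z\in Q_a:\text{the mate of $z$ is in }Q'_{a'}\})-|A|\,\sigma_P .\]
Sum this over the at most two elements $a'$ whose sets $Q'_{a'}$ contain such a mate (a dummy $a'$ has $I(a,a')=0$ and can then be omitted). We get $J(a)\ge y(Q_a)-y(\text{loose points of }Q_a)-2|A|\sigma_P$. As $\ell(a)\le y(Q_a)$, this proves~\eqref{eq:local}.

Finally, sum~\eqref{eq:local} over $a\in A$, and then over the pieces with weights $\lambda_P$. Each pair of $O'$ is split with weight at most $\xi$, so $e(S)\le\xi v'(O')+\frac{s^2}2\sigma\le2\xi+s^2\sigma$.
\end{proof}

We now apply this lemma to $S=X\cup Y\cup Z$. For $W\subseteq S$, let $\ins(W)$ be the sum of the shares $p_j(a)$ such that both $a$ and $a_j$ belong to $W$.

\begin{claim}\label{cl:static}
With the notation of Lemma~\ref{lem:partners}, for every $W\subseteq S$,
\begin{equation}\label{eq:ellin}
\ell(W)\ge L(W)-f(K)/\eps\qquad\text{and}\qquad\ins(W)\le4\big(\ell(W)-f(W)+f(K)\big).
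\end{equation}
Furthermore,
\begin{align}
\E f\big(X\cup Z\cup Y[\tfrac34]\big)&\le f(X)+f(Z)+\tfrac38\big(\ell(Y)+\ins(Y)\big)+e(S)+f(K),\label{eq:Y}\\
G&\le\tfrac9{16}\ell(Z)+\tfrac12\ins(Z)+2e(S)+2f(K).\label{eq:Z}
\end{align}
\end{claim}

\begin{proof}
By submodularity, for all sets $W$ and $R$,
\begin{equation}\label{eq:subadd}
f(W\mid R)\le f(K)+\sum_{a\in W}g(a\mid R).
\end{equation}
Applied to $W[\eps]$ and $R=\emptyset$, this gives the first part of~\eqref{eq:ellin}. Also, Lemma~\ref{lem:partners} gives
\begin{equation}\label{eq:point}
g(a\mid R)\le e(a)+p_1(a)+p_2(a)-\max\{p_j(a):a_j\in R\},
\end{equation}
where an empty maximum is $0$. Write $g(W)=\sum_{a\in W}g(a\mid W_{<a})$ for a uniformly random order of $W$. Among the partners of $a$ in $W$, the one with the larger share precedes $a$ with probability $1/2$. Hence $g(W)\le\ell(W)-\ins(W)/4$. Since $g(W)\ge f(W)-f(K)$, the second part of~\eqref{eq:ellin} follows.

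Fix $a$, and write $p=p_1(a)+p_2(a)\le\ell(a)$. Let $p^{\rm in}$ be the total share of the partners that are in the same class as $a$. An absent partner is treated as a member of $X$.

For $a\in Y$, inequality~\eqref{eq:point} gives $g(a\mid X\cup Z)\le e(a)+p/2+p^{\rm in}/2$, whether $a$ has zero, one or two partners in $Y$. Together with~\eqref{eq:subadd} and $f(X\cup Z)\le f(X)+f(Z)$, this gives~\eqref{eq:Y}.

For $a\in Z$, inequality~\eqref{eq:point} gives the following upper bounds.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
classes of the partners & $\E g(a\mid X\cup Y[\frac34])-e(a)$ & $g(a\mid Y)-e(a)$\\\hline
$X,X$ & $\min_jp_j\le p/2$ & $p$\\
$X,Y$ & $\frac34\min_jp_j+\frac14\max_jp_j\le p/2$ & $p$\\
$Y,Y$ & $\frac14p+\frac9{16}\min_jp_j\le\frac{17}{32}p$ & $p/2$\\
exactly one in $Z$ & $p^{\rm in}+\frac14(p-p^{\rm in})\le p/2+p^{\rm in}/2$ & $p$\\
$Z,Z$ & $p=p/2+p^{\rm in}/2$ & $p$
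\end{tabular}
\end{center}
In each row, the first bound plus $1/16$ of the second is at most $\frac9{16}p+\frac12p^{\rm in}$. Summing over $Z$ and using~\eqref{eq:subadd} gives~\eqref{eq:Z}.
\end{proof}

\subsection{The Approximation Ratio}

We show that $\E f(S)>1/2+\delta$ after some step. Assume the contrary. Inequality~\eqref{eq:Z} will then limit the growth of $G$ to the rate $9/16$, whereas~\eqref{eq:Y} will force a strictly larger rate.

Number the steps of phase $Z$ by $j=0,\dots,\beta/h-1$. We denote by $\av q$ the expectation of a quantity $q$ just before step $j$, and we set $t=jh$. Let $\Gamma_j=\av{\Gamma(S)}$, and let $\Gamma_*$ be the average of the $\Gamma_j$.

\begin{claim}\label{cl:gamma}
We have $\av{f(S)}\ge1/2-\delta$ for all $j$, and $\Gamma_*\le\eps^3$.
\end{claim}

\begin{proof}
By~\eqref{eq:driftf}, each step replaces $x=\E f(S)-1/2$ by at least $(1-2h)x+h(\eps\,\E\Gamma(S)-\delta)$. Initially $x=-1/2$. So at any time after $T$ we have $x\ge-e^{-2T}/2-\delta/2\ge-\delta$. Keeping the terms $\Gamma_j$, the final value of $x$ is at least $-\delta+\eps\beta(1-2\beta)\Gamma_*$. By assumption it is at most $\delta$, hence $\Gamma_*\le4\delta/(\eps\beta)=\eps^3$.
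\end{proof}

\begin{claim}\label{cl:lower}
Up to an additive error $O(\eps)$, the following bounds hold for all $j$:
\begin{gather*}
\av{L(S)}\ge1,\qquad\av{L(X\cup Y)}\ge1-t,\qquad\av{L(X)}\ge1-\alpha-t,\\
\av{f(Y)}\ge\alpha-2\alpha(\alpha+t),\qquad\av{f(Z)}\ge t-2t^2,\qquad\av{f(Y\mid X)}\ge\tfrac\alpha2(1-\alpha-t).
\end{gather*}
\end{claim}

\begin{proof}
Suppose that $u_0=0$ and $u_{i+1}\ge(1-ch)u_i+h(r_i-5\eps)$, where $1\le c\le2$. Then
\begin{equation}\label{eq:rec}
u_N\ge\sum_{i<N}h(1-ch)^{N-1-i}\,r_i-5\eps .
\end{equation}
By~\eqref{eq:driftphi}, the expectation of each potential satisfies such a recursion, with $r_i=0$ in the inactive phases. We also use $(1-ch)^m\ge1-chm$.

For the three potentials $L$, take $c=1+\eps$ and $r_i=1$ in the active phases. If the potential has been inactive for time $t'\in\{0,t,\alpha+t\}$, the sum in~\eqref{eq:rec} is at least $(1-ct')(1-e^{-T})/c\ge1-t'-O(\eps)$. For $f(Y)$ and $f(Z)$, take $c=2$ and $r_i=1$ in the active phase. For $f(Y\mid X)$, take $c=1$ and $r_i=1/2-\delta$ in phase $Y$, which is allowed by our assumption on $\E f(S)$.
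\end{proof}

Define $\Delta_j=\xi+s^2(\eps+\Gamma_j/\eps^2)$, and write $x\lesssim x'$ for $x\le x'+O(\Delta_j)$. By Claim~\ref{cl:gamma} and the choice of $\eps$, the average of the $\Delta_j$ is at most $3\xi$.

Apply Lemma~\ref{lem:partners} to the state before step $j$. We have $\av{f(K)}/\eps\le2\Gamma_j/\eps^2$. By Claim~\ref{cl:gamma}, the first part of~\eqref{eq:ellin}, and Claim~\ref{cl:lower},
\[\av{\ell(S)}\le1+O(\eps)\qquad\text{and}\qquad\av\sigma=O(\eps+\Gamma_j/\eps^2).\]
Therefore $\av{e(S)}\lesssim0$ and $\av{f(K)}\lesssim0$. Subtracting from $\av{\ell(S)}$ the lower bounds on $\av{\ell(X\cup Y)}$ and $\av{\ell(X)}$, we get
\[\av{\ell(Z)}\lesssim t\qquad\text{and}\qquad\av{\ell(Y)}\le\av{\ell(Y\cup Z)}\lesssim\alpha+t .\]
The second part of~\eqref{eq:ellin} and Claim~\ref{cl:lower} then give
\[\av{\ins(Z)}\lesssim8t^2\qquad\text{and}\qquad\av{\ins(Y)}\lesssim8\alpha^2+5t .\]
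Substituting in~\eqref{eq:Z}, we obtain the upper bound
\begin{equation}\label{eq:upper}
\av G\lesssim\tfrac9{16}t+4t^2 .
\end{equation}

Next we bound the rate of $G$ from below. By~\eqref{eq:subadd}, $\av{f(Z)}\lesssim t$ and $\av{f(Y\cup Z)}\lesssim\alpha+t$. Also $f(X)\le f(S)-f(Y\mid X)$, so $\av{f(X)}\lesssim\frac12-\frac\alpha2(1-\alpha-t)$. By~\eqref{eq:Y},
\[\av{\E f(X\cup Z\cup Y[\tfrac34])}\lesssim\frac12-\frac\alpha2(1-\alpha-t)+t+\frac38\big(\alpha+8\alpha^2+6t\big)\le\frac12-\frac\alpha8+4\alpha^2+\frac72t .\]
As $\alpha=2^{-7}$, it follows that
\[\av{r_G}\ge\frac9{16}+\frac\alpha{16}-4\alpha^2-4t-O(\Delta_j)=\frac9{16}+2^{-12}-4t-O(\Delta_j).\]
This holds at every step of phase $Z$. Applying~\eqref{eq:rec} with $c=1$, and using $h\sum_i\Delta_i\le3\xi$, we get
\begin{equation}\label{eq:lower}
\av G\ge t(1-t)\big(\tfrac9{16}+2^{-12}-4t\big)-O(\xi)\ge\big(\tfrac9{16}+2^{-12}\big)t-5t^2-O(\xi).
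\end{equation}

Comparing~\eqref{eq:upper} with~\eqref{eq:lower} gives $2^{-12}t-9t^2\le O(\Delta_j)$. Since $t\le2^{-17}$, the left-hand side is at least $2^{-13}t$. The average of $t$ over phase $Z$ is at least $\beta/4$. Averaging over $j$ thus yields $2^{-32}\le O(\xi)$, which is false if $\xi$ is a sufficiently small absolute constant.

For this choice of $\xi$, some step has $\E f(S)>1/2+\delta$. Taking into account the estimates and the guess of $\tau$, the ratio of Algorithm~\ref{alg:main} is at least $(1/2+3\delta/4)(1-\delta/4)\ge1/2+\delta/2$. This proves Theorem~\ref{thm:main} with $\delta_0=\delta/2$. \qed

\section{Adding Knapsack Constraints}\label{sec:knapsack}

We now prove Theorem~\ref{thm:half}(ii). Random exchanges make it possible to control the costs in the same way as the potentials. Let $c_1,\dots,c_d$ be the nonnegative cost functions, with $d\ge1$. Let $\xi>0$ be small, and set $s=s(\xi)$, $\eta=\xi^3/(3ds)$ and $q=\lceil d/(\eta\xi)\rceil$.

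We first remove the expensive elements by standard partial enumeration (see, \emph{e.g.},~\cite{KST}). Guess the set $D$ of the first $q$ elements of an optimal solution in greedy order, or the whole solution if it is smaller. Each of its other elements has marginal value at most $\OPT/q$ with respect to $D$. Contract $\ol D$, replace $f$ by $f(\cdot\mid D)$, and subtract the cost of $D$ from the budgets. Then discard every element that costs more than an $\eta$ fraction of some remaining budget. At most $d/\eta$ optimal elements are discarded, so we lose at most $\xi\cdot\OPT$.

Rescale the nonzero budgets to $1$ and ignore the others, so that all costs are at most $\eta$. Let $O$ be an optimal solution of this residual instance, and normalize as in~\eqref{eq:norm} with $\zeta=\xi$.

Set $h=1/(4n)$. Starting from $S=\emptyset$, perform $\lceil\ln(1/\xi)\rceil/h$ steps. Each step applies a random exchange $(A,B)$ of size at most $s$. Its distribution maximizes $\E f(S')$ subject to
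\[\E c_i(B)\le(1-\xi)h\qquad\text{and}\qquad h\,c_i(S)\le\E c_i(A)\le2h\,c_i(S)\qquad\text{for all }i .\]
One feasible distribution picks each exchange of Corollary~\ref{cor:exch} with probability $h$ times its weight, and then replaces $B$ by $\emptyset$ with probability $\xi$. By~\eqref{eq:chain}, we therefore have $\E f(S')\ge f(S)+h(1-\xi-2f(S))$. The final set thus satisfies $\E f(S)\ge1/2-\xi$.

Fix one cost function $c$. The constraints give $\E c(S')\le(1-h)c(S)+h(1-\xi)$, so the expected cost never exceeds $1$. As $c(A)$ and $c(B)$ are at most $s\eta$, the conditional variance of $c(S')$ is at most
\[s\eta\,\E[c(A)+c(B)]\le s\eta h\,(1+2c(S)).\]
Let $x(S)=\max\{0,c(S)-(1-\xi)\}$. Every random variable $U$ satisfies $\E\max\{0,U\}^2\le\max\{0,\E U\}^2+\mathrm{Var}(U)$, and hence
\[\E\,x(S')^2\le(1-h)\,x(S)^2+s\eta h\,(1+2c(S)).\]
By induction, $\E\,x(S)^2\le3s\eta$ at all times. By Markov's inequality, the final set exceeds this budget with probability at most $3s\eta/\xi^2=\xi/d$.

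We return $D\cup S$ if all budgets are respected, and $D$ otherwise. Since the normalized function is at most $1$, this loses at most $\xi$ in expectation. The overall ratio is $1/2-O(\xi)$, which completes the proof. \qed

\section{Conclusion and Open Questions}

Theorem~\ref{thm:decomp} makes local search with nearly lossless exchanges available for matroid parity in general matroids, and Theorem~\ref{thm:main} shows that the natural ratio $1/2$ can be exceeded. The optimal ratio remains unknown. It lies between $1/2+\delta_0$ and $1-1/e$, and a substantial value of $\delta_0$ will probably require a different argument.

Two further questions arise from the proofs. First, we do not know whether $1/2$ can be exceeded under additional knapsack constraints, because keeping the set $K$ of Lemma~\ref{lem:step} may violate the budgets. Second, our exchanges have size $O(1/\xi^2)$, whereas $O(1/\xi)$ suffices for two matroids. It would be interesting to know whether this gap is necessary.

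\end{document}
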